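# On Geometric Control of Waves in Domains with Rough Boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the geometric control condition implies exact observability, exact controllability and exponential boundary stabilization of the wave equation well below the $C^2$ boundary regularity required so far. The controlled part of the boundary may be any Lipschitz surface. The reflecting Dirichlet part may be any $C^1$ surface whose normal satisfies a logarithmic condition, which holds for a Baire-generic $C^1$ surface. All conclusions persist under perturbations of the domain and the coefficients that are small in the Lipschitz norm. They therefore cover reflecting walls that are nowhere $C^1$. The main tool is a family of nonlocal multipliers that preserve the support of a solution.

**Keywords and phrases:** boundary control, geometric control condition, Lipschitz domains, conservative systems, semiclassical measures.

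**Mathematics subject classification:** 93B07, 93C20, 93D15, 35L05.

**Contents.** 1 Introduction. 2 Functional-Analytic Framework. 3 Rays and Geometric Control. 4 Transport at a Rough Boundary. 5 Boundary Control and Observation. 6 Applications.

## 1 Introduction

Acoustic waves in a domain $\Omega\subseteq\mathbb R^n$ are described by the system
$$
\left(\partial_t\begin{pmatrix}\rho&0\\0&a^{-1}\end{pmatrix}-\begin{pmatrix}0&\operatorname{div}\\ \nabla&0\end{pmatrix}\right)\begin{pmatrix}v\\ \zeta\end{pmatrix}=0 .
$$
With $v=\partial_tu$ and $\zeta=a\nabla u$, this is the wave equation
$$
\rho\,\partial_t^2u+Lu=0,\qquad L=-\operatorname{div}a\nabla. \tag{1}
$$
Acting on $v$ and the normal component of $\zeta$ along part of the boundary turns it into a control system. Weiss and Tucsnak [21] showed that a suitable choice of input and output makes this system well-posed and conservative. Picard, Trostorff and Waurick [14] placed it in a framework that needs no boundary smoothness, and left controllability and stability aside. Here we ask how much of the theory of controllability and stability survives on rough domains.

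For smooth data the answer is the theorem of Bardos, Lebeau and Rauch [1]: control is possible if every reflected ray meets the control region in time. This condition is essentially necessary [4]. Burq [2] reduced the regularity to $C^3$ boundaries and $C^2$ coefficients. To our knowledge, the best result so far is due to Burq, Dehman and Le Rousseau [3]. They treat $C^2$ boundaries and $C^1$ coefficients, and prove stability under small Lipschitz perturbations of the coefficients. The multiplier method [10, 7] tolerates rougher boundaries, but it needs geometric hypotheses much stronger than the ray condition.

Flattening the boundary costs one derivative. A $C^1$ wall then produces merely continuous coefficients, and a small Lipschitz perturbation of a wall produces a perturbation of the coefficients that is small only in $L^\infty$. For such coefficients observability fails in general [5].

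We show that boundary roughness of this kind is nevertheless harmless. Suppose that $\Omega$ is Lipschitz, that the coefficients are $C^1$, and that the uncontrolled Dirichlet part of the boundary is $C^1$, with a normal whose modulus of continuity $\delta$ satisfies
$$
\liminf_{r\to0}\ \delta(r)\log(1/r)=0 .
$$
Then the geometric control condition in time $T$ implies exact observability in every time greater than $T$ (Theorem 5.2). For boundary control it also implies exponential decay under velocity feedback (Theorem 6.1). Both statements remain true for all domains and coefficients that are sufficiently close in the Lipschitz norm.

We use the established strategy of deriving a transport equation for a semiclassical measure [6, 2, 3]. The new step is the treatment of the boundary, which is never flattened. We test the equation with averages of translates of the solution in a direction $Z$ pointing into $\Omega$. Such averages still vanish on the boundary. Their symbols are functions of $Z\cdot\xi$ that are holomorphic in a half-plane, as in the theory of Wiener–Hopf and Toeplitz operators (compare [16]). We choose them to be real on the characteristic set. The boundary contribution then involves only frequencies at which the equation is elliptic.

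Three limitations should be stated. We have not removed the logarithmic condition, so we do not obtain the result for *every* $C^1$ wall. Neumann walls are not treated. The size of the admissible perturbations is not explicit.

Section 2 collects the analytic tools, and Section 3 defines rays and the control condition. Section 4 contains the propagation theorem. Section 5 derives observability and controllability from it. Section 6 treats the conservative acoustic system and gives examples.

## 2 Functional-Analytic Framework

Let $n\ge2$, and let $\Omega\subseteq\mathbb R^n$ be bounded, open and connected, with boundary $\Gamma$. The real function $\rho$ and the real symmetric matrix $a$ are of class $C^1$ on $\mathbb R^n$, uniformly positive, and bounded together with their derivatives. We write
$$
\langle f,g\rangle=\int f\bar g,\qquad \|w\|_{1,k}^2=\|\nabla w\|^2+k^2\|w\|^2,\qquad \partial_aw=\nu\cdot a\nabla w,
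$$
where $\nu$ is the outer normal.

**Definition 2.1.** A unit vector $Z$ is *inward* at $x_0\in\Gamma$ if there are $r,\gamma>0$ such that $x+v\in\Omega$ whenever $x\in\overline\Omega\cap B_r(x_0)$, $0<|v|<2r$ and $\big|v/|v|-Z\big|<\gamma$.

The inward directions at a point form an open set, and near that point $\Gamma$ is a Lipschitz graph over each $Z^\perp$. We assume throughout that $\Omega$ is Lipschitz, that is, that every boundary point has an inward direction.

**Definition 2.2.** An *$\varepsilon$-perturbation* of $(\Omega,a,\rho)$ is a triple $(\Phi(\Omega),a',\rho')$, with $\Phi:\mathbb R^n\to\mathbb R^n$ and $a'$ symmetric, such that
$$
\|\Phi-\mathrm{id}\|_{W^{1,\infty}}+\|a'-a\|_{W^{1,\infty}}+\|\rho'-\rho\|_{W^{1,\infty}}\le\varepsilon .
$$

For small $\varepsilon$, the cone property of Definition 2.1 passes to $\Phi(\Omega)$ after shrinking $r$ and $\gamma$. The perturbed domains are therefore uniformly Lipschitz, and the constants in this section are uniform over them.

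Using a partition of unity, fix a smooth compactly supported vector field $X$ such that $-X$ points in an inward direction along $\Gamma$. Let $\Psi_s$ be its flow. For small $s>0$, the layer $S_s=\Omega\setminus\Psi_{-s}(\Omega)$ has width comparable to $s$.

We need two inequalities of Rellich–Nečas type [12]. We prove them by translations, as in [17].

**Lemma 2.3.** *Let $k\ge0$, $w\in H^1(\Omega)$ and $F=(L-k^2\rho)w\in L^2(\Omega)$. There is a Hermitian form $Q$ in $(\nabla w,kw)$, with bounded coefficients independent of $k$, such that*
$$
\mathcal R(w)=\int_\Omega Q(w)-2\operatorname{Re}\langle F,X\cdot\nabla w\rangle
$$
*has the following properties.*

(a) *If $w\in H_0^1(\Omega)$, then $\partial_aw\in L^2(\Gamma)$ and $\|\partial_aw\|_\Gamma^2\le C\,\mathcal R(w)$.*

(b) *If $\partial_aw\in L^2(\Gamma)$, then $\mathcal R(w)\le C(\|\partial_aw\|_\Gamma^2+k^2\|w\|_\Gamma^2)$.*

*Proof.* Put
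$$
\mathfrak q_A(w)=\int_A(a\nabla w\cdot\nabla\bar w-k^2\rho|w|^2),\qquad w_s=w\circ\Psi_s,\qquad e_s=\frac1s\int_{S_s}a\nabla w\cdot\nabla\bar w .
$$
A change of variables gives
$$
\mathfrak q_\Omega(w_s)=\mathfrak q_{\Psi_s(\Omega)}(w)+s\int_\Omega Q(w)+o(s),
$$
and this defines $Q$. Moreover $(w_s-w)/s\to X\cdot\nabla w$ in $L^2$.

(a) Extend $w$ by zero and take $s>0$. Then $w_s\in H_0^1(\Omega)$, and
$$
\mathfrak q_\Omega(w_s-w)=\mathfrak q_\Omega(w_s)-\mathfrak q_\Omega(w)-2\operatorname{Re}\langle F,w_s-w\rangle=s\mathcal R(w)+o(s).
$$
Since $w_s=0$ on $S_s$, we get $\limsup e_s\le\mathcal R(w)$. Apply Green's formula to a Lipschitz function $\phi$ multiplied by a cut-off that equals $1$ on $\Gamma$, vanishes in $\Omega\setminus S_s$ and has gradient $O(1/s)$. Letting $s\to0$ gives $|\langle\partial_aw,\phi\rangle|\le C\mathcal R(w)^{1/2}\|\phi\|_\Gamma$.

(b) For $s>0$, Green's formula gives
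$$
\mathfrak q_\Omega(w_{-s})-\mathfrak q_\Omega(w)\ge2\operatorname{Re}\langle F,w_{-s}-w\rangle+2\operatorname{Re}\langle\partial_aw,w_{-s}-w\rangle_\Gamma-O(s^2).
$$
Integration along the flow gives $\|w_{-s}-w\|_\Gamma\le Cs\,e_s^{1/2}$. Dividing by $s$, we obtain
$$
\mathcal R(w)\le-e_s+C\|\partial_aw\|_\Gamma e_s^{1/2}+Ck^2\|w\|_\Gamma^2+o(1).
$$
Young's inequality finishes the proof. ∎

In particular,
$$
\|\partial_aw\|_\Gamma^2\le C\|w\|_{1,k}\big(\|w\|_{1,k}+\|(L-k^2\rho)w\|\big)\qquad(w\in H_0^1(\Omega)). \tag{2}
$$
Let $u$ solve (1) with Dirichlet condition, and let
$$
E(u)=\tfrac12\int_\Omega(\rho|\partial_tu|^2+a\nabla u\cdot\nabla\bar u)
$$
be its energy. Apply (a) with $k=0$ and integrate by parts in time. This gives the usual admissibility estimate
$$
\int_t^{t+1}\|\partial_au\|_\Gamma^2\le CE(u). \tag{3}
$$

Next we recall semiclassical measures [6, 22]. Write $D=-i\nabla$, and give $H_h^1$ the norm $(\|v\|^2+\|h\nabla v\|^2)^{1/2}$. Its dual is $H_h^{-1}$. Let $I$ be an interval and $h_j\to0$. If $(v_j)$ is bounded in $L^2(I;H_{h_j}^{-1})$, then along a subsequence there is a nonnegative Radon measure $\mu$ with
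$$
\int\chi(t,x)b(\xi)\,d\mu=\lim_j\int_I\langle\chi\,b(h_jD)v_j,v_j\rangle\,dt\qquad(\chi,b\in C_c^\infty).
$$
A pair of sequences likewise has a mixed measure. If one sequence is bounded in $L^2(I;L^2)$ and the other in $L^2(I;H_h^1)$, bounded smooth $b$ are also allowed.

For a unit vector $Z$ put $D_Z=Z\cdot D$. If $m(\tau)=\int K(s)e^{-is\tau}ds$ with $K$ rapidly decreasing, then
$$
m(hD_Z)v=\int K(s)\,v(\cdot-hsZ)\,ds. \tag{4}
$$
Hence the commutator of $m(hD_Z)$ with a Lipschitz function is $O(h)$ on $L^2$. If $c_j\to c\in C_c^1$ in $W^{1,\infty}$, Taylor's formula gives, in operator norm,
$$
[m(h_jD_Z),c_j]=-ih_j(Z\cdot\nabla c)\,m'(h_jD_Z)+o(h_j). \tag{5}
$$

Finally, we use the following consequence of Smirnov's decomposition theorem ([19, Theorem C]; see also [13]).

**Theorem 2.4.** *Let $\mathbf T$ be a compactly supported vector measure on $\mathbb R^N$ whose divergence is a nonzero finite measure. Then there is a rectifiable arc in $\operatorname{supp}\mathbf T$, starting in $\operatorname{supp}(\operatorname{div}\mathbf T)^+$ and ending in $\operatorname{supp}(\operatorname{div}\mathbf T)^-$, whose unit tangent equals $d\mathbf T/d|\mathbf T|$ at almost every point of the arc.*

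## 3 Rays and Geometric Control

Fix open sets $\omega,O\subseteq\mathbb R^n$, either of which may be empty. We observe in $\Omega\cap\omega$ and on $\Gamma\cap O$. The *reflecting part* of the boundary is the compact set
$$
\Gamma_0=\Gamma\setminus(\omega\cup O).
$$

**Definition 3.1.** *Condition* (R) holds if $\Gamma_0$ has a neighborhood $\Gamma'$ in $\Gamma$ that is a $C^1$ hypersurface, and if
$$
\delta(r)=\sup\{|\nu(x)-\nu(y)|:x,y\in\Gamma',\ |x-y|\le r\}
$$
satisfies $\liminf_{r\to0}\delta(r)\log(1/r)=0$.

**Remark 3.2.** Condition (R) holds if the normal is Hölder or Dini continuous, and it is vacuous if $\Gamma_0=\emptyset$. It also holds for a dense $G_\delta$ set of $C^1$ boundaries. Indeed, for each $N$ the requirement that $\delta(r)\log(1/r)<1/N$ for some $r<1/N$ holds on a $C^1$-neighborhood of every smooth boundary.

Put $p(x,\xi)=a(x)\xi\cdot\xi-\rho(x)$ and $H_p=\partial_\xi p\cdot\nabla_x-\partial_xp\cdot\nabla_\xi$.

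**Definition 3.3.** An *uncontrolled ray of duration $T$* consists of a Lipschitz curve $x:[0,T]\to\overline\Omega\setminus\omega$ and a function $\xi$ of bounded variation such that $p(x,\xi)=0$ almost everywhere and
$$
\dot x=\frac{a\xi}{\rho},\qquad d\xi=-\frac{\partial_xp}{2\rho}\,dt-\nu(x)\,d\lambda .
$$
Here $\lambda$ is a finite nonnegative measure carried by $\{t:x(t)\in\Gamma_0\}$. The *geometric control condition* $\mathrm{GCC}(T)$ states that no such ray exists.

**Remark 3.4.** This is the law of elastic impact [18]. Atoms of $\lambda$ are specular reflections, and the diffuse part of $\lambda$ describes gliding. An uncontrolled ray may touch $\Gamma\cap O$ only if it is not deflected there. This corresponds to the exclusion of diffractive points in [1]. No curvature enters the definition, and rays need not be determined by their initial data.

## 4 Transport at a Rough Boundary

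**Theorem 4.1.** *Assume* (R). *Let $(\Omega_j,a_j,\rho_j)$ be $\varepsilon_j$-perturbations with $\varepsilon_j\to0$ and boundaries $\Gamma_j$. Let $h_j\to0$ and $I=(0,T')$. Suppose that $w_j\in L^2(I;H_0^1(\Omega_j))\cap H^1(I;L^2(\Omega_j))$ satisfy*
$$
(h_j^2L_j-\rho_j)w_j=h_j(2i\rho_j\partial_tw_j+r_j),\qquad\|\rho_j^{1/2}w_j(t)\|=1,
$$
*and that*

(i) *$r_j\to0$ and $h_j^{1/2}\partial_tw_j\to0$ in $L^2(I\times\Omega_j)$;*

(ii) *$g_j=h_j\partial_{a_j}w_j$ is bounded in $L^2(I\times\Gamma_j)$;*

(iii) *$w_j\to0$ in $L^2(I\times(\Omega_j\cap\omega))$, and $g_j\to0$ in $L^2(I\times(\Gamma_j\cap K))$ for each compact $K\subseteq O$.*

*Then for each $T<T'$ there is an uncontrolled ray of duration $T$ for $(\Omega,a,\rho)$.*

The proof occupies this section. We drop the index $j$ where possible and extend $w$ by zero. With $P=h^2L-\rho$, the equation on $\mathbb R^n$ reads
$$
Pw=hF+G,\qquad F=2i\rho\,\partial_tw+r,\qquad\langle G,v\rangle=h\int_{\Gamma_j}g\,\bar v. \tag{6}
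$$
The sequence $w$ is bounded in $L^2(I;H_h^1)$. By the trace inequality $h\|v\|_{\Gamma_j}^2\le C\|v\|_{H_h^1}^2$, the sequence $h^{-1/2}G$ is bounded in $L^2(I;H_h^{-1})$. Passing to a subsequence, let $\mu$ and $\sigma$ be the semiclassical measures of $w$ and $h^{-1/2}G$.

Choose constants with $a_j\ge a_*>0$ and $\rho_j\le\rho^*$, and put $\tau_0=(2\rho^*/a_*)^{1/2}$. The form of $P$ is uniformly coercive in $H_h^1$ on functions whose semiclassical frequencies satisfy $|\xi|\ge\tau_0$. Since $Pw\to0$ in $L^2(I;H_h^{-1})$, the high-frequency part of $w$ tends to zero in $L^2(I;H_h^1)$. We obtain the following facts:

- $\mu$ is carried by $\{p=0,\ x\in\overline\Omega\setminus\omega\}$, on which $|\xi|\le\tau_0/\sqrt2$.
- The $t$-marginal of $\rho\mu$ is Lebesgue measure.
- $\sigma$ is carried by $\{x\in\Gamma\setminus O\}$.

For a symbol $b$ put
$$
\mathcal T(b)=\int\big(\rho\,\partial_tb+\tfrac12H_pb\big)\,d\mu .
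$$

### 4.1 One-Sided Multipliers

**Lemma 4.2.** *Let $x_0\in\mathbb R^n$, and let $Z$ be a unit vector that is inward at $x_0$ if $x_0\in\Gamma$. Let $\chi\in C_c^\infty(I\times\mathbb R^n)$ be real and supported sufficiently near $x_0$. For real $\varphi\in C_c^\infty(\{|\tau|>\tau_0\})$ put*
$$
m_\varphi(\tau)=\int\frac{\varphi(\tau')}{\tau'-\tau}\,d\tau'\qquad(|\tau|\le\tau_0).
$$
*Then*
$$
\mathcal T\big(\chi\,m_\varphi(Z\cdot\xi)\big)=-\pi\int\frac{\chi\,\varphi(Z\cdot\xi)}{p}\,d\sigma. \tag{7}
$$

*Proof.* Multiply $w$ by a smooth cut-off that equals $1$ near $\operatorname{supp}\chi$. We take it supported in a ball on which the cone property holds for large $j$, or which misses $\Gamma_j$ if $x_0\notin\Gamma$. This multiplies $G$ by the cut-off and adds to $F$ a bounded term vanishing near $\operatorname{supp}\chi$. It changes neither side of (7).

*Step 1: a test function without boundary values.* Put
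$$
K(s)=-i\,\mathbf 1_{s>0}\int\varphi(\tau')e^{is\tau'}d\tau' .
$$
The corresponding symbol in (4) is
$$
m(\tau)=\int\frac{\varphi(\tau')}{\tau'-\tau+i0}\,d\tau'=m_1(\tau)-i\pi\varphi(\tau),
$$
where $m_1$ is real and equals $m_\varphi$ on $[-\tau_0,\tau_0]$.

By the cone property, $\chi\,w(\cdot-hsZ)$ vanishes outside $\Omega_j$ for every $s>0$. Hence $\langle G,\chi m(hD_Z)w\rangle=0$. Writing $M=m_1(hD_Z)$, we conclude that
$$
\operatorname{Im}\langle G,\chi Mw\rangle=-\pi\operatorname{Re}\langle G,\chi\varphi(hD_Z)w\rangle .
$$
Testing (6) with $\chi Mw$ therefore gives
$$
\frac1h\operatorname{Im}\langle Pw,\chi Mw\rangle-\operatorname{Im}\langle F,\chi Mw\rangle=-\frac\pi h\operatorname{Re}\langle G,\chi\varphi(hD_Z)w\rangle. \tag{8}
$$
We integrate (8) over $I$ and pass to the limit.

*Step 2: the left-hand side.* Put $b=\chi m_1(Z\cdot\xi)$ and $W=h\nabla w$. Then
$$
\langle Pw,\chi Mw\rangle=\langle aW,\chi MW\rangle-\langle\rho w,\chi Mw\rangle+h\langle aW,(\nabla\chi)Mw\rangle .
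$$
The operator $M$ is selfadjoint. By (5), the imaginary parts of the first two terms, divided by $h$, contribute
$$
-\tfrac12\int\big(Z\cdot\partial_x(\chi p)\big)m_1'\,d\mu=-\tfrac12\int\partial_xp\cdot\nabla_\xi b\,d\mu .
$$
Here we used that $p\mu=0$. The last term contributes $\int a\xi\cdot\nabla_xb\,d\mu$.

Since $[M,\chi\rho]=O(h)$, assumption (i) gives
$$
\int_I\operatorname{Im}\langle F,\chi Mw\rangle\,dt=\int_I2\operatorname{Re}\langle\rho\,\partial_tw,\chi Mw\rangle\,dt+o(1)\longrightarrow-\int\rho\,\partial_tb\,d\mu .
$$
So the left-hand side of (8) converges to $\mathcal T(b)$.

*Step 3: the right-hand side.* Take a real $\psi\in C_c^\infty(\{|\tau|>\tau_0\})$ that equals $1$ on $\operatorname{supp}\varphi$, and put
$$
w^\sharp=h^{-1/2}\psi(hD_Z)w,\qquad G^\sharp=h^{-1/2}\psi(hD_Z)G .
$$
Let $y$ be the coordinate along $Z$, and write $\Gamma_j$ as $y=f_j(x')$. Up to a bounded factor, $G^\sharp$ equals
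$$
h^{-1/2}\,\check\psi\big((y-f_j(x'))/h\big)\,g(t,x').
$$
It is therefore bounded in $L^2(I\times\mathbb R^n)$. This bound holds for every $\psi\in C_c^\infty(\mathbb R)$.

The commutator $[P,\psi(hD_Z)]$ is $O(h)$ from $H_h^1$ to $H_h^{-1}$. Together with (i), this gives
$$
Pw^\sharp=G^\sharp+o(1)\quad\text{in }L^2(I;H_h^{-1}).
$$
By coercivity, $w^\sharp$ is bounded in $L^2(I;H_h^1)$. The mixed measure $\sigma'$ of $G^\sharp$ and $w^\sharp$ satisfies $p\sigma'=\psi(Z\cdot\xi)^2\sigma$. Consequently
$$
\frac1h\int_I\langle G,\chi\varphi(hD_Z)w\rangle\,dt=\int_I\langle G^\sharp,\chi\varphi(hD_Z)w^\sharp\rangle\,dt+o(1)\longrightarrow\int\frac{\chi\varphi(Z\cdot\xi)}p\,d\sigma .\qquad∎
$$

So far only the Lipschitz property of $\Gamma$ has been used.

### 4.2 The Boundary Measure

For $x\in\Gamma'$ put $\mathbf n=-\nu/(a\nu\cdot\nu)^{1/2}$. Every $\xi$ has a unique decomposition $\xi=\eta+s\mathbf n$ with $a\eta\cdot\mathbf n=0$. Then
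$$
p=s^2-\Delta,\qquad\text{where }\Delta=\Delta(x,\eta)=\rho-a\eta\cdot\eta .
$$
For an inward direction $Z$ put
$$
c=Z\cdot\mathbf n>0,\qquad\tau_\pm=Z\cdot\eta\pm c\sqrt\Delta .
$$
If $\Delta\ge0$, the numbers $\tau_\pm$ are real and $|\tau_\pm|\le\tau_0/\sqrt2$. If $\Delta<0$, they are complex conjugates, and we take $\operatorname{Im}\tau_+>0$. We write $m[\tau_+,\tau_-]$ for the divided difference of $m$, which is $m'(\tau_+)$ when the two points coincide.

**Lemma 4.3.** *There is a finite nonnegative measure $\kappa$ in the variables $(t,x,\eta)$, carried by $\{x\in\Gamma_0\}$, with the following property. For $Z$ and $\chi$ as in Lemma 4.2, and for every real rational function $m$ that vanishes at infinity and has all its poles in $\mathbb R\setminus[-\tau_0,\tau_0]$,*
$$
\mathcal T\big(\chi\,m(Z\cdot\xi)\big)=-\pi\int\chi\,c\;m[\tau_+,\tau_-]\,d\kappa. \tag{9}
$$

*Proof.* By the definition of $\sigma$,
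$$
\int\chi b\,d\sigma=\lim h^{1-n}\int_I\iint_{\Gamma_j\times\Gamma_j}\chi(t,x)\,\check b\Big(\frac{x-y}h\Big)g(t,y)\overline{g(t,x)}\,dS_y\,dS_x\,dt .
$$
Let $\chi$ be supported in $I\times B_r(x_0)$ with $x_0\in\Gamma'$. Replacing $b$ by $b(\cdot+s\nu(x_0))$ multiplies the kernel by $e^{-is\nu(x_0)\cdot(x-y)/h}$. For $x,y\in\Gamma_j\cap B_{2r}(x_0)$ we have
$$
|\nu(x_0)\cdot(x-y)|\le\big(C\delta(Cr)+o(1)\big)|x-y| .
$$
By Schur's test, the integral changes by at most
$$
C_{b,s}\,\delta(Cr)\,\|g\|^2_{L^2(I\times(\Gamma_j\cap B_{2r}(x_0)))}+o(1).
$$
Sum over a partition of unity with bounded overlap, and let first $j\to\infty$ and then $r\to0$. It follows that, over $\Gamma'$, the measure $\sigma$ is invariant under the translations $\xi\mapsto\xi+s\nu(x)$. Thus $\sigma=\kappa\otimes ds$ there.

The measure $\kappa$ vanishes over $O$, because $\sigma$ does. It also vanishes over $\omega$. Indeed, the left-hand side of (7) is zero there, so we may take $\chi,\varphi\ge0$ and use that $p>0$ on the support of $\varphi(Z\cdot\xi)$. Hence $\kappa$ is carried by $\Gamma_0$. It is finite by the $L^2$ bound on $G^\sharp$ in Step 3 above.

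If $x_0\notin\Gamma_0$, both sides of (7) vanish for $\chi$ supported near $x_0$. If $x_0\in\Gamma_0$, substitute $\tau=Z\cdot(\eta+s\mathbf n)$ to get
$$
\int\frac{\varphi(Z\cdot(\eta+s\mathbf n))}{s^2-\Delta}\,ds=c\int\frac{\varphi(\tau)\,d\tau}{(\tau-\tau_+)(\tau-\tau_-)} .
$$
For $\tau$ in a compact subset of $\{|\tau|>\tau_0\}$, the distances $|\tau-\tau_\pm|$ are uniformly bounded below. For $\Delta<0$ this follows from $|\tau-\tau_+|^2=c^2p$.

Since $\varphi$ is arbitrary, (7) now gives (9) for $m(z)=(\tau-z)^{-1}$ with $|\tau|>\tau_0$. Differentiating in $\tau$ and using partial fractions proves the claim. ∎

### 4.3 Exclusion of Complex Reflections

The part of $\kappa$ on which $\Delta<0$ would describe reflections between complex directions. Condition (R) is used only to exclude it.

**Lemma 4.4.** $\kappa(\{\Delta<0\})=0$.

*Proof.* Fix $0<\Delta_1<\Delta_2$ and put $\mathcal E=\{-\Delta_2\le\Delta\le-\Delta_1\}$. Let $r$ be small and put $\delta_1=\delta(r)+r$.

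For $x_0\in\Gamma_0$, let $Z$ be the unit vector along $a(x_0)\mathbf n(x_0)$. It is inward. On the part of $\operatorname{supp}\kappa$ over $B_r(x_0)$, the number $c$ lies between two positive constants. There we also have $|Z\cdot\eta|\le C\delta_1|\eta|$, because $a(x)\mathbf n(x)\cdot\eta=0$. If $\Delta<0$, write $\tau_+/\tau_0=z=\alpha+i\beta$. Then $\beta$ is comparable to $|\Delta|^{1/2}$, and
$$
|\alpha|\le C\delta_1(1+\beta). \tag{10}
$$

For $N\in\mathbb N$ define $m$ by
$$
m(\tau_0z)=zH(z),\qquad H(z)=\frac{q(z)^N}{4-z^2},\qquad q(z)=\frac{4(1-z^2)}{4-z^2}.
$$
This function is admissible in (9). Since $0\le q\le1$ on $[-1,1]$, we have $\|m\|_{C^1[-\tau_0,\tau_0]}\le CN$.

For small $\delta_1$, inequality (10) shows that $1-z^2$ and $4-z^2$ have real part at least $(1+\beta^2)/2$. Both have imaginary part $-2\alpha\beta$. Therefore
$$
|\arg H(z)|\le CN\frac{|\alpha|\beta}{1+\beta^2}.
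$$
Take $N=\lfloor c_0/\delta_1\rfloor$ with a small constant $c_0>0$. By (10), at all points with $\Delta<0$ we then have
$$
\tau_0\,m[\tau_+,\tau_-]=\operatorname{Re}H(z)+\frac\alpha\beta\operatorname{Im}H(z)\ge\tfrac12|H(z)| .
$$
Moreover $q(i\beta)>1$ for $\beta>0$. So there is $\gamma>0$ such that $|q(z)|\ge1+\gamma$ on $\mathcal E$ for all small $r$.

Apply (9) with $\chi=\psi(t)\chi_r(x)$, where $0\le\psi\in C_c^\infty(I)$ and $\chi_r\ge0$ is a cut-off supported in $B_r(x_0)$ with $|\nabla\chi_r|\le C/r$. The contribution of $\{\Delta<0\}\setminus\mathcal E$ has a favorable sign. Hence
$$
(1+\gamma)^N\int_{\mathcal E}\psi\chi_r\,d\kappa\le CN\big(r^{-1}\mu(\{x\in B_r(x_0)\})+\kappa(\{x\in B_r(x_0)\})\big).
$$
Summing over a cover of $\Gamma_0$ with bounded overlap gives
$$
\int_{\mathcal E}\psi\,d\kappa\le CN(1+\gamma)^{-N}r^{-1}.
$$
By (R), there is a sequence $r\to0$ along which $N/\log(1/r)\to\infty$. The right-hand side tends to zero along it. ∎

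### 4.4 From Measures to Rays

*Proof of Theorem 4.1.* Define a finite nonnegative measure $\widetilde\kappa$ in the variables $(t,x,\xi)$ by
$$
\int f\,d\widetilde\kappa=\frac\pi2\int\!\!\int_{-1}^1f\big(t,x,\eta+s\sqrt\Delta\,\mathbf n\big)\,ds\,d\kappa .
$$
By Lemma 4.4, identity (9) says that
$$
\mathcal T(b)+\int\mathbf n\cdot\nabla_\xi b\,d\widetilde\kappa=0 \tag{11}
$$
for $b=\chi\,m(Z\cdot\xi)$. Both measures are carried by $\{|\xi|\le\tau_0\}$.

The span of the functions $(2\tau_0-\tau)^{-l}$, $l\ge1$, is dense in $C^1[-\tau_0,\tau_0]$. So (11) holds for every polynomial $m$. The powers $(Z\cdot\xi)^l$, with $Z$ ranging over an open set of directions, span all polynomials in $\xi$. A partition of unity and approximation then give (11) for every $b\in C_c^\infty(I\times\mathbb R^{2n})$.

In other words, the vector measure
$$
\mathbf T=V_1\,\rho\mu+V_2\,\widetilde\kappa,\qquad V_1=\Big(1,\frac{a\xi}\rho,-\frac{\partial_xp}{2\rho}\Big),\qquad V_2=(0,0,\mathbf n),
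$$
is divergence-free on $I\times\mathbb R^{2n}$.

Choose $\psi\in C_c^\infty(I)$ that increases to $1$, equals $1$ on an interval of length greater than $T$, and then decreases. Then $\operatorname{div}(\psi\mathbf T)=\psi'\rho\mu\ne0$. By Theorem 2.4, there is an arc in $\operatorname{supp}\mathbf T$ that crosses this time interval. Its tangent is $\alpha V_1+\beta V_2$ with $\alpha,\beta\ge0$. Here $\alpha>0$ only where $p=0$, and $\beta>0$ only where $x\in\Gamma_0$. The $x$-projection of the arc lies in $\overline\Omega\setminus\omega$.

Along the arc $t$ is nondecreasing, and $x$ is constant wherever $t$ is. Reparametrize by $t$. Let $\lambda$ be the image under $t$ of arc length weighted by $\beta(a\nu\cdot\nu)^{-1/2}$. After restricting and shifting time, we obtain a ray as in Definition 3.3. ∎

## 5 Boundary Control and Observation

For given data, let $\mathcal A$ be the skew-selfadjoint generator of (1) with Dirichlet condition, acting on the energy space. For $U=(u,\partial_tu)$ put
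$$
\mathcal CU=\big(\partial_tu|_{\Omega\cap\omega},\ \partial_au|_{\Gamma\cap O}\big).
$$
We use the same notation for perturbed data, keeping $\omega$ and $O$ fixed.

**Lemma 5.1.** *Assume* (R) *and* $\mathrm{GCC}(T)$, *and let $T_1>T$. There are $\varepsilon,c>0$ with the following property. For every $\varepsilon$-perturbation and every $R\ge1$ there is $k_0$ such that*
$$
\int_0^{T_1}\|\mathcal Ce^{t\mathcal A}U\|^2dt\ge c\|U\|^2
$$
*whenever $|k|\ge k_0$ and $U$ lies in the spectral subspace of $i\mathcal A$ for $[k-R,k+R]$.*

*Proof.* Suppose not. Then for each $j$ there are a $1/j$-perturbation and a number $R_j$ for which the estimate with $c=1/j$ fails at arbitrarily large $|k|$. By complex conjugation we may take $k>0$. Choose such a frequency $k_j\ge jR_j^2$ and a corresponding solution $u_j$.

Put $h_j=1/k_j$, write $u_j=e^{-it/h_j}w_j$, and normalize $\|\rho_j^{1/2}w_j(t)\|=1$. The spectral localization gives
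$$
\|\partial_tw_j\|\le CR_j,\qquad\|\partial_t^2w_j\|\le CR_j^2,\qquad E(u_j)\le Ch_j^{-2}.
$$
The function $w_j$ satisfies the equation of Theorem 4.1 with $r_j=-h_j\rho_j\partial_t^2w_j$. Assumption (i) follows from the choice of $k_j$, assumption (ii) from (3), and assumption (iii) from the failure of the estimate. Theorem 4.1 now contradicts $\mathrm{GCC}(T)$. ∎

**Theorem 5.2.** *Assume that $(\Omega,a,\rho)$ satisfies* (R) *and* $\mathrm{GCC}(T)$, *and let $T'>T$. Then there is $\varepsilon>0$ such that for every $\varepsilon$-perturbation $(\Omega',a',\rho')$, including the unperturbed data, there is $C>0$ with*
$$
E(u)\le C\int_0^{T'}\Big(\int_{\Omega'\cap\omega}|\partial_tu|^2\,dx+\int_{\partial\Omega'\cap O}|\partial_{a'}u|^2\,dS\Big)dt
$$
*for all finite-energy solutions of the Dirichlet wave equation on $\Omega'$.*

*Proof.* Choose $T<T_1<T_2<T'$, and take $\varepsilon$ and $c$ from Lemma 5.1. Fix a real $\vartheta\in C_c^\infty(-1,1)$ with $\int\vartheta^2=1$. For $U\in D(\mathcal A)$ put
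$$
U_k=R^{-1/2}\vartheta\Big(\frac{i\mathcal A-k}R\Big)U=\frac1{\sqrt{2\pi}}\int K_R(s)e^{iks}e^{s\mathcal A}U\,ds .
$$
Here $K_R(s)=R^{1/2}K(Rs)$, where $K$ is a Schwartz function of norm one in $L^2$. We have $\int\|U_k\|^2dk=\|U\|^2$. With $y(t)=\mathcal Ce^{t\mathcal A}U$, Plancherel's theorem in $k$ gives
$$
\int\|\mathcal Ce^{t\mathcal A}U_k\|^2dk=\int|K_R(s)|^2\|y(t+s)\|^2ds .
$$
Suppose that $U$ is spectrally supported in $\{|k|\ge k_0+R\}$. Apply Lemma 5.1 to each $U_k$ and integrate in $k$. With $d=(T_2-T_1)/2$, this yields
$$
c\|U\|^2\le\int_0^{T_1}\!\!\int|K_R(s)|^2\|y(t+s)\|^2ds\,dt\le\int_{-d}^{T_1+d}\|y\|^2dt+o(1)\|U\|^2 .
$$
By (3), the term $o(1)$ tends to zero as $R\to\infty$, independently of $U$. Fixing $R$ large, we obtain exact observability in time $T_2$ on the orthogonal complement of finitely many eigenspaces. In particular, the observation region is not empty.

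No eigenvector of $\mathcal A$ is annihilated by $\mathcal C$. This follows from unique continuation for elliptic equations with Lipschitz coefficients [8, Section 17.2], after extending the eigenfunction by zero across $\partial\Omega'\cap O$ if necessary.

Finally, we use [20, Proposition 6.4.4]. For a skew-selfadjoint generator with compact resolvent and an admissible observation operator, it states that these two facts imply exact observability in every time greater than $T_2$. ∎

The usual duality [10, 20] turns this into a controllability statement.

**Corollary 5.3.** *Under the assumptions of Theorem 5.2, the following hold on every $\varepsilon$-perturbation.*

(a) *If $\omega=\emptyset$, the wave equation is exactly controllable in $L^2\times H^{-1}$ in time $T'$, by Dirichlet data in $L^2((0,T')\times(\partial\Omega'\cap O))$.*

(b) *If $O=\emptyset$, it is exactly controllable in $H_0^1\times L^2$ in time $T'$, by sources in $L^2((0,T')\times(\Omega'\cap\omega))$.*

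## 6 Applications

### 6.1 Boundary Stabilization of Acoustic Waves

Let $\omega=\emptyset$ and $\Gamma_1=\Gamma\cap O$. For $d\in L^\infty(\Gamma_1)$ with $\operatorname{ess\,inf}d>0$, consider
$$
\rho\,\partial_t^2u+Lu=0,\qquad u=0\ \text{ on }\Gamma\setminus\Gamma_1,\qquad\partial_au+d\,\partial_tu=0\ \text{ on }\Gamma_1. \tag{12}
$$
This is the conservative system of [21, Section 7] with zero input; compare [14, Subsection 6.1]. We interpret it weakly on
$$
V=\{u\in H^1(\Omega):u=0\text{ a.e. on }\Gamma\setminus\Gamma_1\}.
$$
No regularity is required of $d$ or of the interface between the two boundary conditions.

**Theorem 6.1.** *Assume* (R) *and* $\mathrm{GCC}(T)$ *for some $T$. There is $\varepsilon>0$ such that, for every $\varepsilon$-perturbation and every such $d$, there are $C,\gamma>0$ with*
$$
E(u(t))\le Ce^{-\gamma t}E(u(0))\qquad(t\ge0)
$$
*for all finite-energy solutions of* (12) *on the perturbed domain.*

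*Proof.* Define $P_d(k):V\to V'$ by
$$
\langle P_d(k)u,v\rangle=\int_\Omega(a\nabla u\cdot\nabla\bar v-k^2\rho u\bar v)+ik\int_{\Gamma_1}d\,u\bar v .
$$
We claim that, for small $\varepsilon$ and all large $k$,
$$
\|u\|_{1,k}\le C\|f\|\qquad\text{whenever }P_d(k)u=f\in L^2. \tag{13}
$$

*Step 1: comparison with a Dirichlet solution.* Fix a perturbation and a coefficient $d$ for which (13) fails, and omit primes. There is a sequence with $k\to\infty$, $\|u\|_{1,k}=1$ and $f\to0$. Testing with $u$ shows that
$$
k\|u\|_\Gamma\to0,\qquad\|\partial_au\|_{\Gamma_1}\to0,\qquad\liminf k\|u\|>0 .
$$
Let $u_D\in H_0^1$ solve
$$
(L-k^2\rho-ik\rho)u_D=f-ik\rho u,
$$
and put $z=u-u_D$. Testing with $u_D$ and using (2), we see that $\|u_D\|_{1,k}$ and $\|\partial_au_D\|_\Gamma$ are bounded. Also $(L-k^2\rho-ik\rho)z=0$.

Let $y\in H_0^1$ solve $(L-k^2\rho+ik\rho)y=z$. The same estimates give $\|\partial_ay\|_\Gamma\le C\|z\|$. By Green's formula, $\|z\|^2=-\langle u,\partial_ay\rangle_\Gamma$. Hence $k\|z\|\to0$.

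For real $\theta\in C_c^\infty(O)$, test the equation for $z$ with $\theta^2z$. The boundary term tends to zero, because $\partial_az$ is bounded in $L^2(\Gamma_1)$ and $\|u\|_\Gamma\to0$. It follows that $\|\theta z\|_{1,k}\to0$. Since this holds for every such $\theta$, we also get $(L-k^2\rho)(\theta z)\to0$ in $L^2$. Therefore $\mathcal R(\theta u_D)-\mathcal R(\theta u)\to0$. Both parts of Lemma 2.3 now give
$$
\|\theta\,\partial_au_D\|_\Gamma^2\le C\mathcal R(\theta u_D)\le C\mathcal R(\theta u)+o(1)\le o(1).
$$

*Step 2: proof of* (13). We have $(L-k^2\rho)u_D=f-ik\rho z\to0$. Put $h=1/k$ and $w=u_D/\|\rho^{1/2}u_D\|$. Then $(h^2L-\rho)w=o(h)$. Moreover, $h\partial_aw$ is bounded in $L^2(\Gamma)$, with an asymptotic bound that is uniform over the perturbations by (2), and it tends to zero on compact subsets of $O$.

Suppose that (13) failed for a sequence of perturbations with $\varepsilon_j\to0$. A diagonal choice would give time-independent functions $w_j$ satisfying the hypotheses of Theorem 4.1 on an arbitrarily long interval. This contradicts $\mathrm{GCC}(T)$.

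*Step 3: the semigroup.* Equation (12) generates a contraction semigroup on $V\times L^2$ with the energy norm, where constants are factored out of $V$ if they belong to it. Its generator $\mathcal A_d$ has compact resolvent. An eigenfunction for a nonzero imaginary eigenvalue has zero Cauchy data on $\Gamma_1$, so it vanishes by unique continuation. Zero is not an eigenvalue, by the energy identity.

If $(ik-\mathcal A_d)(u,v)=(f_1,f_2)$, then
$$
P_d(k)v=ik\rho f_2-Lf_1,\qquad iku=v+f_1,
$$
where $Lf_1\in V'$ is defined by the form of $L$. Estimate (13) and its dual give
$$
\|v\|\le C(\|f_2\|+\|\nabla f_1\|).
$$
Testing with $v$ gives the same bound for $k^{-1}\|\nabla v\|$, and hence for $\|\nabla u\|$. Negative $k$ follow by conjugation. Thus the resolvent is bounded on th e imaginary axis, and the Gearhart–Prüss theorem [15] yields exponential decay. ∎

**Remark 6.2.** For the conservative systems of [21], exponential stability is equivalent to exact controllability and to exact observability [11]. If $\Gamma\setminus\Gamma_1$ has positive measure, Theorem 6.1 therefore gives both properties for the system with input and output.

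### 6.2 Examples

**Example 6.3.** Let $\Omega$ be the unit disc, $a=1$, $\rho=1$ and $O=\emptyset$. Let $\omega$ be a neighborhood of a closed radius, and suppose that it contains $B_r(0)$.

Every ray conserves $|x\wedge\xi|$. If this quantity is less than $r$, the ray enters $B_r(0)$ within time $2$. Otherwise it winds once around the origin within time $2\pi/r$. So $\mathrm{GCC}(T)$ holds for $T>2\pi/r$.

By Theorem 5.2, observability from $\omega$ holds on every domain
$$
\{|x|<1+\varepsilon f(x/|x|)\},\qquad\|f\|_{W^{1,\infty}}\le1,
$$
for $\varepsilon$ below a threshold that does not depend on $f$. The normal of such a domain may be discontinuous at every point.

**Example 6.4.** If $\Gamma\subseteq O$, condition (R) is vacuous and $\Omega$ may be any bounded Lipschitz domain. Then $\mathrm{GCC}(T)$ says that no solution of the free Hamiltonian equations stays in $\overline\Omega$ for time $T$. For $a=1$ and $\rho=1$, exact controllability therefore holds in every time greater than the length of the longest segment contained in $\overline\Omega$.

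**Remark 6.5.** The Lipschitz norm in Definition 2.2 cannot be replaced by a Hölder norm. Start from smooth data, and make a smooth dent in the reflecting wall that contains a periodic ray. By the necessity of geometric control for smooth data [4], this destroys observability. If the dent is scaled down by a factor $s$, the deformation has $C^{0,\alpha}$ norm $O(s^{1-\alpha})$ for each $\alpha<1$.
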